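\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tang}{\mathrm{tang}}
\newcommand{\trans}{\mathrm{trans}}
\def\inn#1#2{\langle#1,#2\rangle}

\begin{document}

\title[Maximal averages over convex hypersurfaces]{Maximal averages over convex hypersurfaces without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

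\begin{abstract}
We consider the Stein--Iosevich--Sawyer problem for the boundary of an arbitrary convex body in $\R^n$, $n\geq 2$. We show that Fourier decay of order $\gamma\in(1/3,1/2]$ implies that the associated maximal operator is bounded on $L^p$ for all $p>1/\gamma$. This range is sharp, and no regularity is assumed. In contrast, for each $\gamma<1/6$ there is a strictly convex curve with decay of order $\gamma$ whose maximal operator is unbounded for every finite $p$. We also extend the maximal theorems of Stein and Bourgain to all convex bodies with curvature bounded below.

The proof rests on a discretised incidence estimate. We remove an exceptional set of tangencies and control what remains in $L^2$ by slicing.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The maximal operator of a convex body}
Let $n\geq 2$, let $K\subset\R^n$ be a compact convex set with the origin in its interior, and let $\sigma$ be surface measure on $\partial K$. We study the operator
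\[
\cM f(x):=\sup_{t>0}\Big|\int_{\partial K}f(x+ty)\ud\sigma(y)\Big|\qquad\text{for }f\in C_c(\R^n).
\]
When $K$ is a ball, $\cM$ is bounded on $L^p$ exactly for $p>n/(n-1)$, by the theorems of Stein \cite{Stein} and Bourgain \cite{Bourgain}. For flatter hypersurfaces, the range is expected to be governed by the decay estimate
\begin{equation}\label{eq: decay}
|\widehat\sigma(\xi)|\leq C|\xi|^{-\gamma}.
\end{equation}

\begin{conjecture}[Stein for $\gamma=1/2$; Iosevich--Sawyer for $\gamma<1/2$]\label{conj}
If \eqref{eq: decay} holds for some $0<\gamma\leq 1/2$, then $\cM$ is bounded on $L^p$ for all $p>1/\gamma$.
\end{conjecture}

The conjecture was posed for smooth hypersurfaces, convex or not; see \cite[Conjecture 1]{Oh}. In that setting it was proved by Iosevich \cite{Iosevich} for $n=2$, by Iosevich and Sawyer \cite{IS} for convex hypersurfaces of finite line type, and by Ikromov, Kempe and M\"uller \cite{IKM} for $n=3$. A class of hypersurfaces in $\R^4$ is treated in \cite{IT}. Oh \cite{Oh} settled the case $\gamma=1/2$ in all dimensions, and showed that any $\gamma>0$ gives boundedness for some finite $p$.

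All these arguments use Taylor expansions of high order. However, the hypothesis and conclusion of Conjecture~\ref{conj} make sense for every convex body, and it is this question that we address.

\subsection{The main results}
We work with the \textit{cap condition}
\begin{equation}\label{eq: cap}
\sigma\big\{y\in\partial K: y\cdot e\geq \max_{z\in K}z\cdot e-\delta\big\}\leq C\delta^\gamma\qquad\text{for all }e\in S^{n-1},\ \delta>0.
\end{equation}
It follows from \eqref{eq: decay} when $\gamma<1$, and it is necessary for boundedness on $L^{1/\gamma}$: see Lemma~\ref{lem: necessary}.

\begin{theorem}\label{thm: main}
Let $n\geq2$ and $1/3<\gamma\leq1/2$. If $K$ satisfies \eqref{eq: cap}, then $\cM$ is bounded on $L^p(\R^n)$ for all $p>1/\gamma$.
\end{theorem}

Thus Stein's conjecture holds for every convex body, and so does that of Iosevich and Sawyer when $\gamma>1/3$. Moreover, for $2\leq q<3$, the operator $\cM$ is bounded for all $p>q$ \emph{if and only if} \eqref{eq: cap} holds for all $\gamma<1/q$. Some restriction on $\gamma$ is unavoidable.

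\begin{theorem}\label{thm: counter}
For every $0<\gamma<1/6$ there is a strictly convex body $K\subset\R^2$ which satisfies \eqref{eq: decay}, but for which $\cM$ is unbounded on $L^p(\R^2)$ for every $p<\infty$.
\end{theorem}

Hence Conjecture~\ref{conj} is false for general convex bodies, as is the analogue of Oh's qualitative theorem. Our last result concerns $p\leq 2$. We call $K$ \textit{uniformly convex} if there is some $R_0$ such that each $y\in\partial K$ lies on the boundary of a ball of radius $R_0$ containing $K$. Such a body may have a dense set of corners.

\begin{theorem}\label{thm: uniform}
If $n\geq2$ and $K$ is uniformly convex, then $\cM$ is bounded on $L^p(\R^n)$ for all $p>n/(n-1)$.
\end{theorem}

We do not decide the range $1/6\leq\gamma\leq1/3$, nor do we resolve Conjecture~\ref{conj} for smooth non-convex hypersurfaces. The closest low-regularity result known to us is that of Pramanik, Yang and Zahl \cite{PYZ}, who prove a Wolff-type maximal estimate, with a $\delta^{-\varepsilon}$ loss, for families of $C^2$ plane curves.

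\subsection{A discretised estimate}
Let $\mu$ be the cone measure on $\partial K$, defined by
\[
\int_{\R^n}g=\int_0^\infty\int_{\partial K} g(sy)s^{n-1}\ud\mu(y)\ud s.
\]
It is comparable to $\sigma$. We write $E^\delta$ for the open $\delta$-neighbourhood of a set $E$. The following estimate allows a different set $E_y$ for each boundary point $y$.

\begin{theorem}[Discretised bound]\label{thm: discretised}
Assume \eqref{eq: cap} with $0<\gamma\leq 1/2$. Let $\varepsilon,A>0$, $0<\delta<1/2$ and $a\geq\delta^A$. Let $E_y\subset\R^n$ be sets such that $\{(y,z):z\in E_y\}$ is open in $\partial K\times\R^n$. Suppose that $F\subset\R^n$ and $t\colon F\to[1/2,2]$ are Borel and that
\[
Y(x):=\{y\in\partial K:x+t(x)y\in E_y\}
\]
satisfies $\mu(Y(x))\geq a$ for all $x\in F$. Then
\begin{equation}\label{eq: discretised}
a^2|F|\lesssim_{\varepsilon,A}\delta^{-1/3-\varepsilon}\max\{\delta,a^{1/\gamma}\}^{\gamma-2/3}\int_{\partial K}|E_y^\delta|\ud\mu(y).
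\end{equation}
\end{theorem}

In the application, $E_y$ is a level set of the part of $f$ which oscillates at frequency about $\delta^{-1}$ in the direction normal to $\partial K$ at $y$. Orthogonality gains a factor $\delta^\gamma$ in the integral, and this beats $\delta^{-1/3}$ when $\gamma>1/3$.

\subsection{Methodology}
Our argument has some resemblance to the work of Hickman and Zahl \cite{HZ} on the strong spherical maximal operator. They discard degenerate tangencies by means of an exceptional set which is common to a whole line of centres. The remainder obeys a good $L^2$ bound after slicing, and finitely many slicing directions cover everything. Our exceptional set lies in frequency space and its contribution must also be estimated.\medskip

\noindent\textit{Lines of centres.} For fixed $y\in\partial K$, the fibres of
\[
\pi_y(x,t):=x+ty
\]
are lines. Along such a line the hypersurfaces $x+t\partial K$ are mutually tangent, with a common normal $\xi(y)$. We declare frequencies close to $\R\xi(y)$ to be exceptional. Once they are removed, the $L^2$ bound reduces to a sublevel set estimate. This is proved by slicing $\partial K$ in $n-1$ directions, and uses only that a transverse line meets $\partial K$ at most twice.\medskip

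\noindent\textit{The exceptional part.} Locally, the exceptional part of $\chi_{E_y}\circ\pi_y$ depends on the single variable $\xi(y)\cdot x+t$. Three such variables are typically independent. So if each $E_y$ has local density $\alpha$, then the relevant points $(x,t)$ have local density about $\alpha^3$ at most. These points fill the $\delta$-neighbourhood of a graph, which has total density $\delta$. Passing through all scales therefore costs at most $\delta^{-1/3}$.

The splitting is a form of the high--low method of Guth, Solomon and Wang \cite{GSW}, and the iteration is modelled on Guth's proof of the multilinear Kakeya inequality \cite{Guth}. For plane curves with continuous non-vanishing curvature, stronger projection estimates follow from decoupling \cite{GGGHMW}.\medskip

\noindent\textit{Caps.} To find three independent normals, we use a two-ends and broad--narrow reduction in the spirit of \cite{Wolff, BG}. Parabolic rescaling is replaced by a normalisation coming from Thompson's metric \cite{Thompson}, and the usual plates are replaced by Macbeath regions \cite{Macbeath}.

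\subsection*{Notational conventions}
Constants implicit in $\lesssim$, $\sim$ and $O(\,\cdot\,)$ may depend on $K$, $\gamma$ and fixed auxiliary parameters, but never on the scales $\delta$, $w$, $\rho$, $\lambda$. We write $X\lessapprox Y$ if $X\lesssim(\log\delta^{-1})^{O(1)}Y$. In powers such as $\delta^{-C\varepsilon}$, $H^C$ and $\lambda^{C\theta}$, the constant $C$ depends only on $n$.

\subsection*{Structure of the article}
In \S\ref{sec: cells} we deduce Theorem~\ref{thm: discretised} from a trilinear estimate, which is proved in \S\ref{sec: slicing}. Theorems~\ref{thm: main} and \ref{thm: uniform} are established in \S\ref{sec: Fourier}. The appendix contains the necessary conditions and the proof of Theorem~\ref{thm: counter}.

\section{Cells and transversality}\label{sec: cells}

\subsection{A decomposition of the boundary}
The orthogonal projection of a cap covers its base. Hence \eqref{eq: cap} implies
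\begin{equation}\label{eq: section}
\cH^{n-1}\big\{z\in K: z\cdot e=\max_{z'\in K}z'\cdot e-s\big\}\lesssim s^\gamma\qquad\text{for }e\in S^{n-1},\ s>0.
\end{equation}

Let $\cL$ be the $(n+1)$-dimensional space of affine functions on $\R^n$. Choose a Borel map $y\mapsto\xi(y)$ on $\partial K$ such that
\[
L_y(z):=1-\xi(y)\cdot z
\]
is non-negative on $K$ and vanishes at $y$. Note that $|\xi(y)|\sim1$. For $0<w\leq1$ define the pseudometric
\[
d_w(y,y'):=\sup_{z\in K}\Big|\log\frac{L_y(z)+w}{L_{y'}(z)+w}\Big|.
\]
A maximal $1$-separated set gives a Borel partition $\cD_w$ of $\partial K$ into \textit{cells} $\Delta$, whose centres $y_\Delta$ are $1$-separated and satisfy $d_w(y,y_\Delta)\leq1$ for $y\in\Delta$.

A $d_w$-ball of radius $O(1)$ about any $y$ meets $O(1)$ cells. Indeed, the corresponding functions $L_{y_\Delta}+w$ form a bounded and separated subset of $\cL$ in the norm $\sup_K|L|/(L_y+w)$. In particular, $\#\cD_1\lesssim1$.

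Given $\Delta\in\cD_w$, set
\[
L_\Delta:=L_{y_\Delta}+w\qquad\text{and}\qquad\|L\|_\Delta:=\sup_K|L|/L_\Delta.
\]
For $y\in\Delta$ we have $L_\Delta\sim L_y+w$ on $K$. Evaluating at $y$ and at $0$, and then using \eqref{eq: cap}, gives
\begin{equation}\label{eq: cell}
L_\Delta(y)\sim w,\qquad\|L_y\|_\Delta\sim1,\qquad\mu(\Delta)\lesssim w^\gamma.
\end{equation}

\begin{lemma}\label{lem: line}
Let $\Delta\in\cD_w$, let $H\geq2$ and let $\ell$ be an affine line in $\cL$. The set of $y\in\Delta$ for which $L_y$ lies within $\|\cdot\|_\Delta$-distance $H^{-1}$ of $\ell$ meets $O(\log H)$ cells of $\cD_{w/H}$.
\end{lemma}

\begin{proof}
For each such $y$, choose $\tilde L_y\in\ell$ with $|\tilde L_y-L_y|\leq L_\Delta/H$ on $K$, and put $P_y:=\tilde L_y+2L_\Delta/H$. On $K$ we have
\[
P_y\sim L_y+w/H\qquad\text{and}\qquad L_\Delta/H\leq P_y\leq CL_\Delta.
\]
The second condition cuts out a segment of the line $\ell+2L_\Delta/H$, with endpoints $P^0$ and $P^1$, say. Write $P_y=sP^0+(1-s)P^1$. Since $P^i/H\lesssim P_y$, we obtain
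\[
P_y\sim\max\{s,H^{-1}\}P^0+\max\{1-s,H^{-1}\}P^1\qquad\text{on }K.
\]
Up to factors of $2$, there are $O(\log H)$ possible pairs of coefficients. Each pair corresponds to a set of $d_{w/H}$-diameter $O(1)$.
\end{proof}

\subsection{Reduction to a trilinear estimate}
We may suppose that $1/\varepsilon$ is an integer, that $\delta$ is small in terms of $\varepsilon$, that $F$ is bounded and that the integral in \eqref{eq: discretised} is finite. Set $H:=\delta^{-\varepsilon^2}$. We call $U_1,U_2,U_3\subset\Delta$ \textit{transverse} if
\begin{equation}\label{eq: transverse}
\Big\|\sum_{i=1}^3c_iL_{y_i}\Big\|_\Delta\gtrsim H^{-2}\max_i|c_i|\qquad\text{for all }y_i\in U_i,\ c_i\in\R.
\end{equation}

\begin{proposition}\label{prop: trilinear}
Let $\delta\leq w\leq1$ and $\Delta\in\cD_w$, and let $U_1,U_2,U_3\subset\Delta$ be transverse. Suppose that $F'\subset F$ is Borel and $\mu(Y(x)\cap U_i)\geq a'\geq\delta^{O(1)}$ for all $x\in F'$ and all $i$. Then
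\begin{equation}\label{eq: trilinear}
(a')^2|F'|\lesssim\delta^{-1/3-C\varepsilon}w^{\gamma-2/3}\int_\Delta|E_y^\delta|\ud\mu(y).
\end{equation}
\end{proposition}

We postpone the proof and first derive the discretised bound.

\begin{proof}[Proof of Theorem~\ref{thm: discretised}]
Let $w_j:=H^{-j}$ for $0\leq j\leq J:=\varepsilon^{-2}$, so that $w_J=\delta$. Put $a_j:=ca(\log\delta^{-1})^{-2j}$ with $c:=1/\#\cD_1$. For $x\in F$, let $j$ be the largest index for which some $\Delta\in\cD_{w_j}$ satisfies
\[
\mu(Y(x)\cap\Delta)\geq a_j,
\]
and choose one such cell. This partitions $F$ into Borel sets $F_{j,\Delta}$. If $F_{j,\Delta}\neq\emptyset$, then $w_j\gtrapprox\max\{\delta,a^{1/\gamma}\}$ by \eqref{eq: cell}. Since $\gamma<2/3$ and $\varepsilon$ is arbitrary, it suffices to prove \eqref{eq: trilinear} with $F'=F_{j,\Delta}$, $a'=a_j$ and $w=w_j$, and then sum.

Suppose first that $j=J$. The function $G:=\int_\Delta\chi_{E_y^\delta}\circ\pi_y\ud\mu(y)$ is at least $a_J$ when $x\in F_{J,\Delta}$ and $|t-t(x)|\leq c'\delta$, for a small constant $c'$. By Cauchy--Schwarz and \eqref{eq: cell},
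\[
a_J^2\,\delta\,|F_{J,\Delta}|\lesssim\|G\|_{L^2(\R^n\times[0,3])}^2\lesssim\delta^\gamma\int_\Delta|E_y^\delta|\ud\mu(y),
\]
which is the desired bound for $w=\delta$.

Now let $j<J$. Independently of $x$, partition $\Delta$ into at most $H^C$ Borel sets $U$, on each of which $y\mapsto L_y$ varies by at most $H^{-3}$ in $\|\cdot\|_\Delta$. Given $x\in F_{j,\Delta}$, call $U$ heavy if $\mu(Y(x)\cap U)\geq H^{-C}a_j/2$. The part $Y'$ of $Y(x)$ lying in heavy sets has measure at least $a_j/2$.

By Lemma~\ref{lem: line} and the maximality of $j$, those $y\in Y'$ with $L_y$ within $H^{-1}$ of a given line have measure $O(a_{j+1}\log H)<a_j/2$. We can therefore choose $y_1,y_2,y_3\in Y'$ such that $\|L_{y_2}-L_{y_1}\|_\Delta>H^{-1}$, and such that $L_{y_3}$ is at distance more than $H^{-1}$ from the line through $L_{y_1}$ and $L_{y_2}$.

Let $b$ be the left-hand side of \eqref{eq: transverse} for these points. Evaluation at $0$ gives $|c_1+c_2+c_3|\leq2b$, whence
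\[
\|c_2(L_{y_2}-L_{y_1})+c_3(L_{y_3}-L_{y_1})\|_\Delta\lesssim b.
\]
It follows that $|c_3|\lesssim Hb$, and then that $|c_1|,|c_2|\lesssim H^2b$. This bound survives perturbations of size $H^{-3}$, so the heavy sets containing $y_1,y_2,y_3$ are transverse. There are at most $H^{3C}$ possible triples. We split $F_{j,\Delta}$ accordingly and apply Proposition~\ref{prop: trilinear} to each part.
\end{proof}

\section{Slicing and the trilinear estimate}\label{sec: slicing}

\subsection{Normalising a cell}
Fix $\Delta\in\cD_w$. We identify $\cL$ with the dual of $\R^{n+1}$ by
\[
\inn{L}{(x,t)}:=\xi\cdot x+\tau t\qquad\text{for }L(z)=\tau-\xi\cdot z.
\]
Put $\Psi(z):=wL_\Delta(z)^{-1}(-z,1)$ for $z\in K$, so that $\inn{L}{\Psi(z)}=wL(z)/L_\Delta(z)$. The set $\Psi(K)$ is the section of the convex cone over $(-K)\times\{1\}$ by the hyperplane $\Pi:=\{\inn{L_\Delta}{\,\cdot\,}=w\}$. In particular, it is convex.

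By John's theorem there is a Euclidean norm on $\cL$ with $\|L\|\sim w\|L\|_\Delta$. Let $\fB\subset\R^{n+1}$ be the unit ball of the dual norm. This ellipsoid is comparable to the convex hull of $\pm\Psi(K)$. We claim that
\begin{equation}\label{eq: ball}
\fB\subset B(0,C),\qquad(0,cw)\in\fB,\qquad|\fB|\lesssim w^{1+\gamma}
\end{equation}
for some constants $C,c>0$. The first two assertions hold because $L_\Delta\geq w$ on $K$ and $L_\Delta(0)\leq2$. For the third, \eqref{eq: section} shows that the convex hull $\Omega$ of $\Psi(K)\cup\{0\}$ has volume
\[
\frac1{n+1}\int_K\Big(\frac{w}{L_\Delta(z)}\Big)^{n+1}\ud z\lesssim\sum_{k\geq0}2^{-k(n+1)}(2^kw)^{1+\gamma}\lesssim w^{1+\gamma}.
\]
The Rogers--Shephard inequality $|\Omega-\Omega|\lesssim|\Omega|$ now gives the claim. In this section, distances in $\cL$ refer to $\|\cdot\|$.

\subsection{Removing the exceptional set}
The next lemma says that a thin slab meets $\Delta$ in a small set, once the points of near tangency are discarded.

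\begin{lemma}\label{lem: sublevel}
For all $L\in\cL$ and $s>0$, the set
\[
Z:=\{y\in\Delta:|L(y)|\leq1,\ \dist(L,\R L_y)\geq s\}
\]
satisfies $\mu(Z)\lesssim w^\gamma/s$.
\end{lemma}

\begin{proof}
By \eqref{eq: cell} we may assume that $s$ is large. In this proof, angles, gradients and Hausdorff measures refer to the Euclidean structure with unit ball $\fB$.

The set $\Sigma:=\{r\Psi(y):y\in Z,\ 0<r\leq1\}$ is a Lipschitz graph over its projection to the $x$ variable. That projection has measure $\sim\mu(Z)$, since $L_\Delta\sim w$ on $\Delta$. By \eqref{eq: ball} and the area formula,
\[
w\mu(Z)\sim\big|\Sigma+\{0\}\times[0,w]\big|\lesssim|\fB|\,\cH^n(\Sigma)\lesssim w^{1+\gamma}\cH^{n-1}(\Psi(Z)).
\]
It thus suffices to show that $\cH^{n-1}(\Psi(Z))\lesssim1/s$.

Let $v$ be the gradient of $\inn{L}{\,\cdot\,}$ within $\Pi$. For $y\in Z$, let $\mathbf n(y)$ be the unit normal to $\Psi(K)$ within $\Pi$ at $\Psi(y)$ determined by $L_y$. Write
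\[
L=\alpha L_y+\beta w^{-1}L_\Delta+L',
\]
with $L'$ orthogonal to $L_y$ and $L_\Delta$. Pairing with $\Psi(y)$ gives $|\beta|\lesssim1+\|L'\|$. Since $\|w^{-1}L_\Delta\|\sim1$ and $s$ is large, it follows that $\|L'\|\gtrsim s$. Moreover, $\|L'\|$ is the length of the component of $v$ orthogonal to $\mathbf n(y)$.

Choose orthonormal directions $e_1,\dots,e_n$ in $\Pi$ with $e_1$ parallel to $v$. By the above, $Z$ is covered by the refinements
\[
Z_k:=\{y\in Z:|\mathbf n(y)\cdot e_k|\geq cs/|v|\},\qquad2\leq k\leq n.
\]
Slice $\Psi(Z_k)$ by lines parallel to $e_k$. By convexity, each line contains at most two of its points. The set $\Psi(Z_k)$ lies in a bounded part of a slab of width $2/|v|$ normal to $e_1$, so its projection along $e_k$ has measure $O(1/|v|)$. This projection has Jacobian at least $cs/|v|$ almost everywhere. Hence $\cH^{n-1}(\Psi(Z_k))\lesssim1/s$.
\end{proof}

For $y\in\Delta$, choose linear coordinates $(z_1,\dots,z_n)$ on $\R^n$, measurably in $y$, in which $\pi_y\fB$ is the unit ball and $z_n$ is a multiple of $\xi(y)\cdot z$. A \textit{$y$-cube} is a dyadic cube in these coordinates. For dyadic $\rho$, let $\bbE_{y,\rho}$ be the operator which averages in $(z_1,\dots,z_{n-1})$ over dyadic cubes of side $\rho$, leaving $z_n$ fixed.

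\begin{lemma}\label{lem: L2}
Let $\rho\leq1$ be dyadic, let $(g_y)_{y\in\Delta}$ be a measurable family in $L^2(\R^n)$, and put $h_y:=g_y-\bbE_{y,\rho}g_y$. For any fixed $C_1$,
\[
\Big\|\int_\Delta h_y\circ\pi_y\ud\mu(y)\Big\|_{L^2(\R^n\times[-C_1,C_1])}^2\lesssim w^\gamma\rho\int_\Delta\|g_y\|_2^2\ud\mu(y).
\]
\end{lemma}

\begin{proof}
For a frequency $\xi$, let $s_y(\xi)$ be the length of the vector formed by its first $n-1$ components in the coordinates dual to $(z_1,\dots,z_n)$. Put $m_y(\xi):=\min\{1,\rho s_y(\xi)\}$. The Poincar\'e inequality on cubes gives
\[
|\inn{h_y}{\phi}|=|\inn{g_y}{\phi-\bbE_{y,\rho}\phi}|\lesssim\rho\|g_y\|_2\|s_y\widehat\phi\|_2
\]
for Schwartz functions $\phi$. Together with $\|h_y\|_2\leq\|g_y\|_2$, this yields
\begin{equation}\label{eq: Poincare}
\|\widehat h_y/m_y\|_2\lesssim\|g_y\|_2.
\end{equation}

The map $\xi\mapsto\xi\circ\pi_y$ is an isometry from the dual coordinates into $\cL$, and it sends $\xi(y)$ to $L_y$. If $L(z)=\tau-\xi\cdot z$, then $\xi\circ\pi_y=L-L(y)$. Since $\|1\|\lesssim1$, we deduce that
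\[
s_y(\xi)\leq\dist(L,\R L_y)+O(1)\qquad\text{whenever }|L(y)|\leq1.
\]
By Lemma~\ref{lem: sublevel} and \eqref{eq: cell}, uniformly in $(\xi,\tau)$,
\begin{equation}\label{eq: multiplier}
\int_{\{y\in\Delta:|\tau-\xi\cdot y|\leq1\}}m_y(\xi)^2\ud\mu(y)\lesssim w^\gamma\sum_{k\geq0}2^{-k}\min\{1,2^k\rho\}^2\lesssim w^\gamma\rho.
\end{equation}

Take a Schwartz function $\psi$ with $|\psi|\geq1$ on $[-C_1,C_1]$ and $\widehat\psi$ supported in $[-1,1]$. The Fourier transform of $\psi(t)\int_\Delta h_y(x+ty)\ud\mu(y)$ is
\[
\int_\Delta\widehat h_y(\xi)\widehat\psi(\tau-\xi\cdot y)\ud\mu(y).
\]
Apply Cauchy--Schwarz with \eqref{eq: multiplier}, integrate in $(\xi,\tau)$, and use \eqref{eq: Poincare}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: trilinear}}
Let $R$ be a power of $2$ with $R\sim\delta^{-\varepsilon}$, and let $C_0$ be a large constant. We prove the following statement by induction on the scale.

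\begin{lemma}\label{lem: induction}
Let $\rho=R^{-m}$, where $0\leq m\leq2/\varepsilon$ is an integer, and let $\emptyset\neq I\subset\{1,2,3\}$. Suppose that:
\begin{enumerate}[i)]
\item $\nu\colon\R^{n+1}\to[0,\Lambda]$ is integrable and vanishes for $|t|>3+C_0\rho$, where $\Lambda\leq C_0/(\rho w)$;
\item $\int\nu(x,t)\ud t\leq1$ for all $x$;
\item $(T_y)$ is a measurable family, each $T_y$ is a union of $y$-cubes of side $\rho$, and $\int_{U_i}|T_y|\ud\mu(y)\leq S_i$ for $i\in I$, where $0<S_i<\infty$;
\item $\mu\{y\in U_i:\pi_y\zeta\in T_y\}\geq a_i\geq\delta^{O(1)}$ whenever $\nu(\zeta)>0$ and $i\in I$.
\end{enumerate}
Then
\begin{equation}\label{eq: induction}
\prod_{i\in I}\frac{a_i^2\|\nu\|_1}{w^{\gamma-1}S_i}\lessapprox H^{6m}R^{\#I}\Lambda w.
\end{equation}
\end{lemma}

\begin{proof}
We induct on $m+\#I$. Put $G_i:=\int_{U_i}\chi_{T_y}\circ\pi_y\ud\mu(y)$. If $m=0$, then Cauchy--Schwarz and \eqref{eq: cell} give
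\[
a_i^2\|\nu\|_1\leq\int G_i^2\nu\lesssim\Lambda w^\gamma S_i.
\]
Each factor in \eqref{eq: induction} is then $O(\Lambda w)$. As $\Lambda w\leq C_0$, this suffices.

Now let $m\geq1$ and $\rho':=R\rho$. The density of $T_y$ in a $y$-cube of side $\rho'$ is either $0$ or lies in $[R^{-n},1]$. We pigeonhole this density, shrinking the $T_y$ and restricting $\nu$ to a subset. At the cost of logarithmic factors in $a_i$ and $\|\nu\|_1$, we may assume that for $y\in U_i$ it is either $0$ or lies in $(\alpha_i/2,\alpha_i]$. Decompose
\[
G_i=G_i^\tang+G_i^\trans,\qquad G_i^\tang:=\int_{U_i}(\bbE_{y,\rho'}\chi_{T_y})\circ\pi_y\ud\mu(y).
\]

\noindent\textit{The transverse case.} Suppose that, for some $i$, the set $\{G_i^\trans\geq a_i/2\}$ carries at least a quarter of the mass of $\nu$. Lemma~\ref{lem: L2} gives $a_i^2\|\nu\|_1\lesssim\Lambda w^\gamma\rho'S_i$. The $i$th factor in \eqref{eq: induction} is therefore
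\[
\lesssim R\Lambda\rho w\lesssim R\min\{1,\Lambda w\}.
\]
If $I=\{i\}$, we are done. Otherwise we apply the induction hypothesis to $I\setminus\{i\}$.\medskip

\noindent\textit{The tangential case.} In the remaining case we may restrict $\nu$ to the set where $G_i^\tang\geq a_i/2$ for all $i\in I$, retaining a quarter of its mass. Measuring distances in the coordinates attached to $y$, let $T_y'$ be the union of the $y$-cubes of side $\rho'$ lying within $2\rho'$ of such a cube which meets $T_y$. Let $T_y''$ be the union of those lying within $\rho'$ of $T_y'$. Then
\begin{equation}\label{eq: thickened}
\int_{U_i}|T_y''|\ud\mu(y)\lesssim S_i/\alpha_i.
\end{equation}
After pigeonholing once more, we may assume that there are $a_i'\geq a_i$ with
\begin{equation}\label{eq: a prime}
a_i'\leq\mu\{y\in U_i:\pi_y\zeta\in T_y'\}\leq2a_i'\qquad\text{whenever }\nu(\zeta)>0.
\end{equation}

Let $B$ be a translate of $\rho'\fB$ containing a point $\zeta$ with $\nu(\zeta)>0$, and let $y\in U_i$. Then $\bbE_{y,\rho'}\chi_{T_y}$ vanishes on $\pi_yB$ unless $\pi_y\zeta\in T_y'$. Furthermore, $\pi_yB$ meets $O(1)$ of the $y$-cubes of side $\rho'$. So on $\pi_yB$ we have
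\[
\bbE_{y,\rho'}\chi_{T_y}(z)\leq\phi_y(z_n)\qquad\text{for some $\phi_y\geq0$ with}\qquad\int_\R\phi_y\lesssim\alpha_i\rho'.
\]

The functional $z_n\circ\pi_y$ equals $\pm L_y/\|L_y\|$. Given $y_i\in U_i$ for $i\in I$, these functionals define a linear map to $\R^{I}$. By \eqref{eq: transverse}, its singular values relative to $\fB$ are $\gtrsim H^{-2}$. The image of normalised Lebesgue measure on $B$ therefore has density $O(H^6(\rho')^{-\#I})$. Using Fubini's theorem and \eqref{eq: a prime}, we conclude that
\begin{equation}\label{eq: local}
\frac1{|B|}\int_B\nu\lesssim\frac{\Lambda}{|B|}\int_B\prod_{i\in I}\frac{G_i^\tang}{a_i}\lesssim H^6\Lambda\prod_{i\in I}\frac{\alpha_ia_i'}{a_i}.
\end{equation}

Define $\nu':=\nu*\chi_{\rho'\fB}/|\rho'\fB|$ and $\Lambda':=\sup\nu'$. Then $\Lambda'$ is controlled by the right-hand side of \eqref{eq: local}. The function $\nu'$ has the same mass as $\nu$ and satisfies ii).

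By ii), the integral of $\nu$ over any translate $B$ of $\rho'\fB$ is at most the measure of the projection of $B$ to the $x$ variable. By \eqref{eq: ball}, this is $O(|B|/(\rho'w))$. The first inclusion in \eqref{eq: ball} controls the support of $\nu'$. Hence i) holds at scale $\rho'$, provided $C_0$ is large. Finally, iv) holds for $\nu'$, $T_y''$ and $a_i'$.

The induction hypothesis and \eqref{eq: thickened} now give
\[
\prod_{i\in I}\frac{\alpha_i(a_i')^2\|\nu\|_1}{w^{\gamma-1}S_i}\lessapprox H^{6(m-1)}R^{\#I}\Lambda'w\lesssim H^{6m}R^{\#I}\Lambda w\prod_{i\in I}\frac{\alpha_ia_i'}{a_i}.
\]
Cancelling $\alpha_ia_i'$ and using $a_i'\geq a_i$ closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: trilinear}]
For a small constant $c$, let $\nu$ equal $\Lambda:=(2c\delta)^{-1}$ on
\[
\{(x,t):x\in F',\ |t-t(x)|\leq c\delta\}
\]
and vanish elsewhere. Then $\|\nu\|_1=|F'|$. Take $m=2/\varepsilon$, so that $\rho\sim\delta^2$. Let $T_y$ be the union of the $y$-cubes of side $\rho$ which meet $E_y^{\delta/2}$. By \eqref{eq: ball} we have $T_y\subset E_y^\delta$.

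Lemma~\ref{lem: induction} applies with $I=\{1,2,3\}$, $a_i=a'$ and $S_i=\int_\Delta|E_y^\delta|\ud\mu(y)$. The right-hand side of \eqref{eq: induction} is $O(\delta^{-15\varepsilon}w/\delta)$. Taking cube roots gives \eqref{eq: trilinear}.
\end{proof}

\section{From the discretised estimate to the maximal theorems}\label{sec: Fourier}

\subsection{The local operator}
Set $A_tf(x):=\int f(x+ty)\ud\mu(y)$, so that $\cM f\lesssim\sup_{t>0}A_t|f|$. Let $P_\lambda$, for $\lambda=1,2,4,\dots$, be a smooth Littlewood--Paley decomposition of the identity, with the symbol of $P_\lambda$ supported in $\lambda/2\leq|\xi|\leq2\lambda$ for $\lambda\geq2$.

The \textit{Macbeath region} of an interior point $z$ of $K$, translated to the origin, is
\[
M(z):=\{v\in\R^n:z+v\in K\text{ and }z-v\in K\}.
\]
Let $h_z(\xi):=\max_{v\in M(z)}\xi\cdot v$, and let $\|\cdot\|_K$ be the Minkowski functional of $K$. If $0<s<1$ and $v\in sM(z)$, then
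\begin{equation}\label{eq: Macbeath}
(1-s)M(z)\subset M(z+v)\subset(1+s)M(z),\qquad\Big|\frac{1-\|z+v\|_K}{1-\|z\|_K}-1\Big|\leq s.
\end{equation}
These standard facts follow by applying convexity to the identities
\[
z+v=(1-s)z+s(z+v/s)\qquad\text{and}\qquad(1+s)z=(z+v)+s(z-v/s).
\]

Fix a small $\theta>0$, an integer $N\geq n/\theta$, and a non-negative $\beta\in C_c^\infty((1,2))$ with integral $1$. For large $\lambda$, put
\[
\delta:=\lambda^{-1-\theta}\qquad\text{and}\qquad k(z):=\delta^{-1}\beta\big((1-\|z\|_K)/\delta\big)\|z\|_K^{1-n}.
\]
Let $\varphi_z$ be the $N$-fold convolution of the $L^1$-normalised indicator function of $\lambda^{-\theta}M(z)$. Our model for $A_tP_\lambda$ is
\[
T_t^\lambda f(x):=\int(\varphi_z*P_\lambda f)(x+tz)k(z)\ud z,\qquad T_*^\lambda f:=\sup_{1\leq t\leq2}|T_t^\lambda f|.
\]

\begin{proposition}\label{prop: reduction}
Let $1<p<\infty$. Suppose that, for some $\theta,\eta>0$, we have $\|T_*^\lambda\|_{L^p\to L^p}\lesssim\lambda^{-\eta}$ for all large $\lambda$. Then $\cM$ is bounded on $L^p$.
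\end{proposition}

This is proved in \S\ref{subsec: global}. The orthogonality of the functions $\varphi_z*P_\lambda f$ comes from the following volume bound.

\begin{lemma}\label{lem: volume}
Assume \eqref{eq: cap} with $0<\gamma<1$. For $e\in S^{n-1}$ and $h>0$,
\[
|\{z\in\operatorname{int}K:h_z(e)<h\}|\lesssim h^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
Let $K_s:=\{z\in K:z\cdot e=s\}$ and $W(s):=\cH^{n-1}(K_s)^{1/(n-1)}$. By Brunn--Minkowski, $W$ is concave on the interval where $K_s\neq\emptyset$. Let $d(s)$ be the distance from $s$ to the endpoints of this interval. By \eqref{eq: section} and concavity,
\[
W(s)\lesssim d(s)^{\gamma/(n-1)}\qquad\text{and}\qquad|W'(s)|\leq W(s)/d(s).
\]
The sections with $d(s)\leq4h$ have total volume $O(h^{1+\gamma})$.

If $z\in K_s$ and $h_z(e)<h$, then $z$ lies outside the subset $\frac12(K_{s-h}+K_{s+h})$ of $K_s$. For $d(s)>4h$, Brunn--Minkowski bounds the measure of these $z$ by
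\[
W(s)^{n-1}-\Big(\frac{W(s-h)+W(s+h)}2\Big)^{n-1}\lesssim W(s)^{n-2}\big(2W(s)-W(s-h)-W(s+h)\big).
\]
Since $W'$ is monotone, the integral of the last bracket over $\{D\leq d(s)\leq2D\}$ is $O(h^2D^{\gamma/(n-1)-1})$. This range thus contributes $O(h^2D^{\gamma-1})$. Summing over dyadic $D\geq 2h$ finishes the proof.
\end{proof}

The section function of $M(z)$ in a unit direction $e$ is unimodal, with maximum $O(|M(z)|/h_z(e))$. One integration by parts therefore gives
\begin{equation}\label{eq: phi decay}
|\widehat\varphi_z(\xi)|\lesssim\big(1+\lambda^{-\theta}h_z(\xi)\big)^{-N}.
\end{equation}
Combining this with Lemma~\ref{lem: volume}, Plancherel's theorem and $k\lesssim\delta^{-1}$, we obtain
\begin{equation}\label{eq: orthogonality}
\int\|\varphi_z*P_\lambda f\|_2^2\,k(z)\ud z\lesssim\delta^{-1}\lambda^{-(1-\theta)(1+\gamma)}\|f\|_2^2\leq\lambda^{-\gamma+3\theta}\|f\|_2^2.
\end{equation}

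\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $p>1/\gamma$ and $\eta:=\min\{\gamma p-1,\gamma-1/3\}>0$. We show that, for small $\theta$,
\begin{equation}\label{eq: restricted}
\int(T_*^\lambda f)^p\lesssim\lambda^{-\eta/2}\|f\|_2^2\qquad\text{whenever }|f|\leq1.
\end{equation}
Since $T_*^\lambda$ is uniformly bounded on $L^\infty$, real interpolation then gives power decay at every finite exponent greater than $p$. As $p>1/\gamma$ is arbitrary, Proposition~\ref{prop: reduction} yields the theorem.

Fix $s\in[1-2\delta,1-\delta]$, put $g_y:=\varphi_{sy}*P_\lambda f$, and define
\[
\cG_s(x):=\sup_{1/2\leq t\leq2}\int|g_y(x+ty)|\ud\mu(y),\qquad\Sigma_s:=\int\|g_y\|_2^2\ud\mu(y).
\]
We have $|g_y|\lesssim1$. Since $g_y$ has frequencies $O(\lambda)$, the local Sobolev inequality gives
\[
\big\|\sup_{|v|\leq r}|g_y(\,\cdot+v)|\big\|_2^2\lesssim(1+\lambda r)^n\|g_y\|_2^2.
\]
In particular, $\|\cG_s\|_2^2\lesssim\lambda^n\Sigma_s$. As $p>2$, the set $\{\cG_s\leq\delta^A\}$ contributes $O(\Sigma_s)$ to $\int\cG_s^p$, provided $A$ is large. The same inequality shows that the sets $E_y:=\{|g_y|>b\}$ satisfy $\int|E_y^\delta|\ud\mu(y)\lesssim b^{-2}\Sigma_s$.

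Let $\delta^A\leq a\lesssim1$. If $\cG_s(x)>a$, then there are a rational $t$ and a dyadic $b$ with $a\lesssim b\lesssim1$ such that
\[
\mu\{y:|g_y(x+ty)|>b\}\gtrapprox a/b.
\]
Applying Theorem~\ref{thm: discretised} for each $b$, and using $a/b\gtrsim a$, we find that
\[
a^p|\{\cG_s>a\}|\lessapprox a^{p-2}\delta^{-1/3-\varepsilon}\max\{\delta,a^{1/\gamma}\}^{\gamma-2/3}\Sigma_s.
\]
The right-hand side is largest either at $a=\delta^\gamma$ or at $a\sim1$. In both cases it is $O(\delta^{-\gamma+\eta-\varepsilon}\Sigma_s)$. Summing over dyadic $a$ gives
\[
\int\cG_s^p\lessapprox\delta^{-\gamma+\eta-\varepsilon}\Sigma_s.
\]

By polar coordinates, $T_*^\lambda f$ is at most the average of $\cG_s$ with respect to $\delta^{-1}\beta((1-s)/\delta)\ud s$. The same average of $\Sigma_s$ is the left-hand side of \eqref{eq: orthogonality}. Jensen's inequality now gives \eqref{eq: restricted}, provided $\theta$ and $\varepsilon$ are small in terms of $\eta$.
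\end{proof}

\subsection{Uniformly convex bodies}

\begin{proof}[Proof of Theorem~\ref{thm: uniform}]
When $n=2$, uniform convexity gives \eqref{eq: cap} with $\gamma=1/2$, and Theorem~\ref{thm: main} applies. Let $n\geq3$. By interpolation with $L^\infty$, it suffices to verify the hypothesis of Proposition~\ref{prop: reduction} for $n/(n-1)<p<2$.

Split the support of $k$ into $O(1)$ pieces. After a rotation, near each piece $K$ is the epigraph of a Lipschitz convex function $\Gamma$. Writing $z=(u,z_n)$, we have $c\delta\leq z_n-\Gamma(u)\lesssim\delta$ on the piece. We discard the null set where $\Gamma$ is not differentiable. Uniform convexity gives
\[
\Gamma(u')-\Gamma(u)-\nabla\Gamma(u)\cdot(u'-u)\gtrsim|u'-u|^2,
\]
and hence $|\nabla\Gamma(u)-\nabla\Gamma(u')|\gtrsim|u-u'|$.

For each $u$, let $r$ be the least dyadic number such that
\begin{equation}\label{eq: second difference}
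\Gamma(u+re_i)+\Gamma(u-re_i)-2\Gamma(u)>c\delta
\end{equation}
for some $1\leq i\leq n-1$. Then $\delta\lesssim r\lesssim\delta^{1/2}$. At the cost of a factor $O(\log\lambda)$, we restrict the $z$ integration in $T_t^\lambda$ to a set $V$ on which $r$ and $i$ are fixed.

Slice the $u$ domain by lines parallel to $e_i$. By \eqref{eq: second difference}, the monotone function $\partial_i\Gamma$ increases by at least $c\delta/r$ between $u-re_i$ and $u+re_i$. So on each line, the relevant $u$ for which $\partial_i\Gamma(u)$ lies in a given interval of length $\omega$ have measure
\begin{equation}\label{eq: line count}
O\big(r(1+\omega r/\delta)\big).
\end{equation}
Taking $\omega\sim1$ gives $\int_Vk\lesssim r^2/\delta$. A derivative in $t$ costs a factor $\lambda$, so the restricted maximal operator has $L^1$ norm $O(\lambda^\theta(\lambda r)^2)$.

Now let $|\xi|\sim\lambda$. By \eqref{eq: phi decay}, those $z$ with $h_z(\xi)>\lambda^{2\theta}$ contribute $O(\lambda^{-n})$ to $\int_V|\widehat\varphi_z(\xi)|k(z)\ud z$. By the minimality of $r$, each vector $\frac r2(e_j+\partial_j\Gamma(u)e_n)$ with $j<n$ belongs to $M(z)$. For the remaining $z$ we therefore have
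\[
|\xi_j+\xi_n\partial_j\Gamma(u)|\lesssim\lambda\omega\quad\text{for all }j<n,\qquad\text{where }\omega:=\lambda^{2\theta}/(\lambda r).
\]
Either $\omega\gtrsim1$ or $|\xi_n|\sim\lambda$. In both cases $\nabla\Gamma(u)$, and hence $u$, is confined to a ball of radius $O(\omega)$. Using \eqref{eq: line count} again,
\[
\int_V|\widehat\varphi_z(\xi)|k(z)\ud z\lesssim\lambda^{-n}+\omega^{n-2}r(1+\omega r/\delta)\lesssim\lambda^{C\theta}r(\lambda r)^{2-n}.
\]
By Plancherel's theorem and Sobolev embedding in $t$, the restricted maximal operator has $L^2$ norm $O(\lambda^{1/2+C\theta}r(\lambda r)^{2-n})$.

Write $1/p=1-\vartheta/2$, so that $2/n<\vartheta<1$. Interpolation bounds the $L^p$ norm by a constant times
\[
\lambda^{C\theta}(\lambda r)^{2-n\vartheta}(\lambda^{1/2}r)^\vartheta.
\]
Checking the endpoints $r\sim\delta$ and $r\sim\delta^{1/2}$, this is $O(\lambda^{C\theta-\min\{\vartheta,\,n\vartheta-2\}/2})$. The exponent is negative for small $\theta$.
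\end{proof}

\subsection{From local to global}\label{subsec: global}

\begin{proof}[Proof of Proposition~\ref{prop: reduction}]
Choose $\Phi\sim(1+|\cdot|)^{-2n}$ with $\widehat\Phi$ supported in $B(0,1/2)$, and put $f^*:=\lambda^n\Phi(\lambda\,\cdot)*|f|$. We first claim that
\begin{equation}\label{eq: approximation}
|A_tP_\lambda f-T_t^\lambda f|\lesssim\lambda^{-\theta}A_tf^*\qquad\text{for }1\leq t\leq2.
\end{equation}
The function $g:=P_\lambda f$ satisfies $|g|+\lambda^{-1}|\nabla g|\lesssim f^*$, and $f^*$ varies by a bounded factor over distances $O(\lambda^{-1})$. Hence $A_tg(x)$ differs from $\int g(x+tz)k(z)\ud z$ by $O(\lambda\delta)A_tf^*(x)$. On the other hand,
\[
T_t^\lambda f(x)=\int g(x+tz')\tilde k(z')\ud z',\qquad\tilde k(z'):=\int\varphi_z^t(z'-z)k(z)\ud z,
\]
where $\varphi_z^t$ is defined like $\varphi_z$, with $\lambda^{-\theta}/t$ in place of $\lambda^{-\theta}$.

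Fix $z'$ in the interior of $K$. By \eqref{eq: Macbeath}, $\varphi_z^t(z'-z)$ vanishes unless $z\in z'+2N\lambda^{-\theta}M(z')$. For all $z$ in this set, $k(z)=k(z')+O(\lambda^{-\theta}\delta^{-1})$, and $M(z)$ lies between the dilates $(1\pm2N\lambda^{-\theta})M(z')$. Consequently,
\[
(1-O(\lambda^{-\theta}))\varphi^-\leq\varphi_z^t\leq(1+O(\lambda^{-\theta}))\varphi^+,
\]
where $\varphi^\pm$ are the probability densities built from these two dilates. They do not depend on $z$, so $\int\varphi_z^t(z'-z)\ud z=1+O(\lambda^{-\theta})$. It follows that $\tilde k-k=O(\lambda^{-\theta}\delta^{-1})$. Both functions are supported where $\delta/2\leq1-\|z'\|_K\leq3\delta$, and \eqref{eq: approximation} follows.

Let $m(\lambda)<\infty$ be the $L^p$ norm of the operator $f\mapsto\sup_{1\leq t\leq2}|A_tP_\lambda f|$. Since $f^*=\sum_{\lambda'<\lambda}P_{\lambda'}f^*$, the hypothesis and \eqref{eq: approximation} give
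\[
m(\lambda)\lesssim\lambda^{-\eta}+\lambda^{-\theta}\sum_{\lambda'<\lambda}m(\lambda').
\]
The product $\prod_\lambda(1+O(\lambda^{-\theta}))$ converges, so the partial sums are bounded. Hence $m(\lambda)\lesssim\lambda^{-\eta'}$ with $\eta':=\min\{\eta,\theta\}$.

It remains to combine the dyadic ranges of $t$. Let $B<\infty$ be the $L^p$ norm of $\sup_tA_t|f|$, with $t$ restricted to finitely many intervals $[2^j,2^{j+1}]$. On the $j$th interval, frequencies $O(2^{-j})$ are controlled by the Hardy--Littlewood maximal function. Let $\cM_{j,\lambda}$ be the maximal operator over this interval for frequencies $\sim2^{-j}\lambda$, where $\lambda\geq2$. By scaling, the map $(f_j)\mapsto(\cM_{j,\lambda}f_j)$ has norm $O(\lambda^{-\eta'})$ on $L^p(\ell^p)$. If $p\geq2$, Littlewood--Paley theory gives $B\lesssim1$.

If $p<2$, we use the bootstrap of Nagel, Stein and Wainger \cite{NSW}. By positivity and the Hardy--Littlewood maximal theorem, the same map has norm $O(B)$ on $L^p(\ell^\infty)$. By interpolation, its norm on $L^p(\ell^2)$ is $O(\lambda^{-\eta'p/2}B^{1-p/2})$. Littlewood--Paley theory now gives $B\lesssim1+B^{1-p/2}$, so again $B\lesssim1$. This bound does not depend on the chosen intervals.
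\end{proof}

\appendix

\section{Necessary conditions and a counterexample}

\begin{lemma}\label{lem: necessary}
Let $0<\gamma<1$. If either \eqref{eq: decay} holds or $\cM$ is bounded on $L^{1/\gamma}$, then \eqref{eq: cap} holds.
\end{lemma}

\begin{proof}
Fix $e\in S^{n-1}$ and let $h:=\max_{z\in K}z\cdot e\sim1$. Take a Schwartz function $\psi\geq\chi_{[-1,1]}$. Under \eqref{eq: decay}, the measure of the cap is at most
\[
\int\psi\big((y\cdot e-h)/\delta\big)\ud\sigma(y)\lesssim\delta\int|\widehat\psi(\delta s)||\widehat\sigma(se)|\ud s\lesssim\delta^\gamma.
\]
For the second assertion, let $f$ be the indicator function of $\{|z|<C,\ |z\cdot e|<3\delta\}$. If $|x|\leq3h$ and $x\cdot e=-th$ with $1\leq t\leq2$, then $f(x+ty)=1$ for all $y$ in the cap. These $x$ fill a set of measure $\sim1$, while $\|f\|_{1/\gamma}\sim\delta^\gamma$.
\end{proof}

The counterexample is built from arcs which are extremely close to lattice polygons. That a small set can contain a polygon about every centre is known for squares from work of Keleti, Nagy and Shmerkin \cite{KNS}. Here we need to track the dependence on the number of sides.

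\begin{proof}[Proof of Theorem~\ref{thm: counter}]
Let $q:=1/\gamma>6$. For $j\geq1$ put
\[
I_j:=[2^{-j},2^{1-j}],\qquad L=L_j:=2^{j^2},\qquad\kappa:=L^{2-q}.
\]
Let $Q_L$ be the piecewise linear interpolant of $u^2$ at the points of $L^{-1}\Z$. Define $\Gamma(u):=(1-\kappa)Q_L(u)+\kappa u^2$ on $I_j$, and $\Gamma(u):=u^2$ outside $(0,1]$. This function is strictly convex, and so is the body
\[
K_0:=\{(u,v):\Gamma(u)-4\leq v\leq4-u^2\}.
\]
We shall take $K:=K_0+\omega$ for a suitable $\omega\in[0,1]^2$. The origin is an interior point of $K$.\medskip

\noindent\textit{Fourier decay.} Consider a subinterval of $I_j$ of length $s$. The second difference of $\Gamma$ formed from its endpoints and midpoint is at least $\kappa s^2/2$, and is $\gtrsim s^2$ when $s\geq2/L$. In all cases it is $\gtrsim s^q$. Any interval in $[-2,2]$ has a subinterval of comparable length which lies in a single $I_j$ or outside $(0,1)$. Therefore $\Gamma'$ increases by $\gtrsim s^{q-1}$ across every interval of length $s$ in $[-2,2]$.

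For large $|\xi|$, it follows that the monotone function $\xi_1+\xi_2\Gamma'(u)$ has modulus at least $|\xi|^\gamma$ outside an interval of length $O(|\xi|^{(\gamma-1)/(q-1)})=O(|\xi|^{-\gamma})$. The arclength density has bounded variation, so van der Corput's first derivative test gives \eqref{eq: decay} for the lower arc of $\partial K$. The upper arc is a parabola, and is treated in the same way.\medskip

\noindent\textit{Unboundedness.} Fix a large $j$. Set
\[
\alpha:=L^{1-q/3},\qquad N:=\lfloor j^{-2}L\alpha^{-2}\rfloor,\qquad\Omega:=[0,\alpha/L]\times[0,\alpha],
\]
so that $N\kappa\leq\alpha$. Define
\[
Dx:=(2Lx_1,\,L^2x_2-Lx_1),\qquad\ell_k(x):=(Dx)_2-k(Dx)_1\quad\text{for }0\leq k<L.
\]
If $u\in I_j\cap[k/L,(k+1)/L]$, then the point $y^0:=(u,\Gamma(u)-4)$ satisfies
\begin{equation}\label{eq: near integer}
\ell_k(y^0)=-k(k+1)-4L^2+O(\kappa).
\end{equation}

Every non-zero integer multiple of $D$ preserves Lebesgue measure on $\R^2/\Z^2$. Hence each of the sets
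\[
F_m:=\{x\in[0,1]^2:D(Nx+m\omega)\in\Omega+\Z^2\},\qquad N\leq m<2N,
\]
has measure $\alpha^2/L$. They are disjoint unless $mD\omega\in\Omega-\Omega+\Z^2$ for some $1\leq m<N$. The set of such $\omega$ has measure at most $4N\alpha^2/L\leq4j^{-2}$. By the Borel--Cantelli lemma, we can fix $\omega$ such that $F:=\bigcup_mF_m$ has measure $\sim j^{-2}$ for all large $j$.

Let $x\in F_m$, $t:=m/N$ and $y:=y^0+\omega$, with $y^0$ as in \eqref{eq: near integer}. Then
\[
N\ell_k(x+ty)=\ell_k(Nx+m\omega)+m\ell_k(y^0)\in\Z+O(\alpha).
\]
Thus $x+ty$ belongs to the open set
\[
E:=\{z\in B(0,C):\dist(N\ell_k(z),\Z)<C\alpha\text{ for some }0\leq k<L\},
\]
which has measure $O(L\alpha)=O(L^{2-q/3})$. Consequently $\cM\chi_E\geq2^{-j}$ on $F$, and
\[
\|\cM\|_{L^p\to L^p}^p\gtrsim2^{-jp}j^{-2}2^{j^2(q/3-2)}.
\]
Since $q>6$, the right-hand side tends to infinity with $j$ for every finite $p$.
\end{proof}

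\end{document}
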